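\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\scal}{\mathcal S}
\newcommand{\bcal}{\mathcal B}
\newcommand{\ccal}{\mathcal C}
\newcommand{\nn}{\mathfrak n}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\phi}{\varphi}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{defn}[theo]{{\sc Definition}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title{Nodal intersections and geometric control at complex times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact real analytic surface of negative curvature, every non-geodesic analytic curve of length $L$ meets the nodal set of each eigenfunction of frequency $\lambda$ in at most $(L/\pi+o(1))\lambda$ points. No subsequence is discarded and no asymmetry is assumed. On a compact hyperbolic surface, an $O(\lambda)$ bound holds for every analytic curve and every eigenfunction that does not vanish identically on it. The main tool is a control condition in which geodesics meet the curve at complex times. For a hypersurface of any compact analytic manifold, we bound the density of exceptional eigenfunctions by a phase space integral, which is zero under the hypotheses of Toth and Zelditch. In negative curvature, only mirrors of discrete groups can be bad for a sequence of positive density.
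\end{abstract}

\maketitle

The subject of this article is the estimate
\begin{equation}\label{UB}
\mathcal H^{m-2}(\mathcal N_{\phi_j}\cap H)\le A\lambda_j
\end{equation}
for the intersection of the nodal set $\mathcal N_{\phi_j}$ of a Laplace eigenfunction with a fixed analytic hypersurface $H$. Toth and Zelditch \cite{TZ21} proved it along subsequences of density arbitrarily close to one, provided that $H$ is asymmetric with respect to the geodesic flow and that almost every geodesic crosses $H$. They asked whether the whole sequence can be reached, whether the hypotheses can be weakened, and which hypersurfaces are exceptional. We address these three questions. The answers are complete for hyperbolic surfaces, and Section \ref{OPEN} lists what is left open.

Throughout, $(M,g)$ is a compact connected real analytic Riemannian manifold of dimension $m\ge2$ without boundary. We fix any orthonormal basis of real eigenfunctions, $-\Delta\phi_j=\lambda_j^2\phi_j$, with $\lambda_j$ non-decreasing, and put $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$. A \emph{hypersurface} $H$ is a connected, relatively compact open subset of a connected embedded real analytic hypersurface $H'$. The closed case $H=H'$ is included. A \emph{curve} $\ccal$ of length $L$ is a unit speed analytic map $\alpha:[0,L]\to M$, and $n(\phi_j,\ccal)$ is the number of zeros of $\phi_j\circ\alpha$.

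\begin{defn}[\cite{TZ21}]
Let $\scal$ be an infinite set of indices. Then $H$ is \emph{$\scal$-good} if, for some $a$, we have $\sup_H|\phi_j|\ge e^{-a\lambda_j}$ for all large $j\in\scal$. It is \emph{completely good} if this holds for the set of all indices. It is \emph{$\scal$-bad} if $\lambda_j^{-1}\log\sup_H|\phi_j|\to-\infty$ along $\scal$. The same words apply to curves.
\end{defn}

Goodness implies \eqref{UB} (Proposition \ref{GOOD}), so the work lies in proving goodness. Our first two results concern the whole sequence of eigenfunctions.

\begin{theo}\label{ANOSOV}
Let $M$ be a surface with Anosov geodesic flow, for instance one of negative curvature. Every curve $\ccal$ that is not a geodesic is completely good. More precisely, $\sup_\ccal|\phi_j|\ge e^{-o(\lambda_j)}$, and
\[
\limsup_{j\to\infty}\frac{n(\phi_j,\ccal)}{\lambda_j}\le\frac L\pi .
\]
\end{theo}

\begin{theo}\label{HYP}
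Let $M=\Gamma\backslash\mathbb H^2$ be a compact hyperbolic surface and let $\ccal$ be any curve. There is a constant $A$ such that, for every $j$,
\[
\phi_j|_\ccal\equiv0\qquad\text{or}\qquad n(\phi_j,\ccal)\le A\lambda_j .
\]
Moreover, $\ccal$ is completely good unless it lies on a closed geodesic, the reflection in a lift of which generates with $\Gamma$ a discrete group.
\end{theo}

\subsection{A control condition at complex times}
Let $G^t$ be the geodesic flow on $S^*M$, let $\mu_L$ be the Liouville probability measure, and let $\gamma_\xi$ be the geodesic defined by $\xi\in S^*M$. Let $\Sigma=S^*_HM\setminus S^*H$ be the set of unit covectors over $H$ that are not tangent to $H$. The flowout of \cite{TZ21} is $\FL(H)=\bigcup_tG^t\Sigma$.

Each $\gamma_\xi$ extends holomorphically to a map from a strip $\{t+i\tau:|\tau|<\tau_0\}$ into a Grauert tube $M_{\tau_0}$. The tube function satisfies $\sqrt\rho(\gamma_\xi(t+i\tau))=|\tau|$. Fix a connected complexification $H'_\C\subset M_{\tau_0}$ of $H'$ and a connected open neighborhood $H_\C\Subset H'_\C$ of $\overline H$. We write $\phi_j^\C$ for the holomorphic extension of $\phi_j$, and
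\[
u_j=\lambda_j^{-1}\log|\phi_j^\C| .
\]

\begin{defn}
The \emph{complex flowout} $\FL_\C(H)$ is the set of $\xi\in S^*M$ such that $\gamma_\xi$ meets $H_\C$ transversally at some time $t+i\tau$ with $0<\tau<\tau_0$.
\end{defn}

This set is open and flow invariant. It is non-empty whenever $H$ is not totally geodesic, because it contains geodesics that narrowly miss $H$ (Lemma \ref{MISS}). At a real crossing, a wave can be cancelled on $H$ by its mirror image. At a complex crossing, the mirror image would grow faster than any eigenfunction can, so no cancellation occurs.

A \emph{defect measure} of $\scal$ is a measure $\mu$ on $S^*M$ such that $\langle\mathrm{Op}(a)\phi_j,\phi_j\rangle\to\int a\,d\mu$ for all symbols $a$ of order zero, along some subsequence of $\scal$.

\begin{theo}\label{CONTROL}
{\rm(i)} If every defect measure of $\scal$ gives positive mass to $\FL_\C(H)$, then $H$ is $\scal$-good.

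{\rm(ii)} Suppose that $H$ is not totally geodesic and that every defect measure of $\scal$ has support $S^*M$. Then, along $\scal$, we have $u_j\to\sqrt\rho$ in $L^1_{\rm loc}(H_\C)$ and $\sup_Hu_j\to0$.
\end{theo}

\subsection{Density bounds without asymmetry or full flowout}
Let $r:\Sigma\to\Sigma$ reverse the normal component. Following \cite{TZ13,TZ21}, $H$ is \emph{asymmetric} if, for almost every $\xi\in\Sigma$, there is no $T\neq0$ with $G^T\xi\in\Sigma$ and $G^Tr\xi=rG^T\xi$. We replace this condition by a numerical invariant.

\begin{defn}
If $G^t\xi\in\Sigma$, we call $G^{-t}rG^t\xi$ a \emph{mirror image} of $\xi$. Let $[\xi]$ be the class of $\xi$ in the equivalence relation generated by taking mirror images, and let $\nn(\xi)\in\{1,2,\dots,\infty\}$ be its cardinality. Put
\[
\theta(H)=\int_{S^*M\setminus\FL_\C(H)}\frac{d\mu_L}{\nn}.
\]
\end{defn}

\begin{theo}\label{DENSITY}
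For every $M$ and $H$, there is a set $\scal$ of lower density at least $1-\theta(H)$ such that $H$ is $\scal$-good and \eqref{UB} holds on $\scal$.
\end{theo}

\begin{cor}\label{COR}
{\rm(i)} If $H$ is asymmetric, then $\theta(H)=1-\mu_L(\FL(H)\cup\FL_\C(H))$.

{\rm(ii)} If $\mu_L(\FL(H)\cup\FL_\C(H))=1$, then $\theta(H)\le\frac12$.

{\rm(iii)} If $G^t$ is ergodic and $H$ is not totally geodesic, then $\theta(H)=0$.
\end{cor}

The nodal theorems of \cite{TZ21} for asymmetric hypersurfaces correspond to the case $\mu_L(\FL(H))=1$ of (i). For separating hypersurfaces there is also a bound that involves no dynamics.

\begin{theo}\label{SEP}
Suppose that $H$ is closed and divides $M$ into two domains $\Omega_1,\Omega_2$. Then $H$ is $\scal$-good, and \eqref{UB} holds on $\scal$, for a set $\scal$ of lower density at least $\max_i\vol(\Omega_i)/\vol(M)\ge\frac12$.
\end{theo}

Both density bounds are attained by the equator of the round sphere (Section \ref{EX}).

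\subsection{Bad hypersurfaces in negative curvature}
Write $M=\Gamma\backslash\tilde M$, where $\tilde M$ is the universal cover. Call $H$ a \emph{mirror} if an isometry $\sigma\ne1$ of $\tilde M$ fixes pointwise an open piece of a lift of $H$. In that case $\sigma^2=1$, and by analyticity $\sigma$ fixes a whole component of the preimage of $H'$. We put $\Lambda=\langle\Gamma,\sigma\rangle$.

\begin{theo}\label{NEG}
Let $M$ have negative sectional curvature and any dimension.

{\rm(i)} If $H$ is not a mirror, it is $\scal$-good for a set $\scal$ of density one.

{\rm(ii)} If $H$ is a mirror and $\Lambda$ is not discrete, then $H$ is completely good.

{\rm(iii)} If $H$ is a mirror and $\Lambda$ is discrete, then \eqref{UB} holds for every $j$ such that $\phi_j|_H\not\equiv0$.
\end{theo}

Thus, on every hypersurface of a negatively curved manifold, almost all eigenfunctions either vanish identically or satisfy \eqref{UB}.

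\subsection{Related results and open problems}\label{OPEN}
Complete goodness was proved by Bourgain and Rudnick \cite{BR} for curved arcs on the flat torus, and by Jung \cite{Ju} for geodesic circles and closed horocycles on hyperbolic surfaces. Canzani and Toth \cite{CT} treat hypersurfaces in lacunary regions. Wu and Xiao \cite{WX} treat joint eigenfunctions of integrable systems. They also construct a non-geodesic curve on a Liouville torus on which infinitely many eigenfunctions vanish, so Theorem \ref{ANOSOV} needs some hypothesis on the flow.

The closest precursor of Theorem \ref{CONTROL} is due to El-Hajj and Toth \cite{ET}. They prove goodness of closed curves of positive curvature for quantum ergodic sequences in plane domains, and the idea of exploiting curvature on the complexified curve is theirs. Their proof uses layer potentials. Ours is local and needs only one geodesic in the support of the defect measure. Limits of the kind in Theorem \ref{CONTROL}(ii) were found by Zelditch for ergodic sequences, on the whole tube \cite{Ze07} and on certain geodesics \cite{Ze14}.

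To reach the whole sequence we use the full support theorem of Dyatlov, Jin and Nonnenmacher \cite{DJ,DJN}. Galkowski and Zelditch \cite{GZ} used it to bound from below the \emph{pair} of Dirichlet and Neumann data on a curve; see \cite{GL} for exponential bounds on this pair on general manifolds. Such bounds do not give goodness. The preprint \cite{WZ} asserts a uniform lower bound for the Dirichlet data on every smooth curve of a negatively curved surface. This cannot hold as stated, since odd eigenfunctions vanish on the fixed curves of a reflection. For the same eigenfunctions, the decay of Neumann data on which that argument rests contradicts \cite{GZ}.

Judge and Mondal \cite{JM} used the group generated by $\Gamma$ and reflections to study totally geodesic hypersurfaces on which an eigenfunction vanishes exactly. Theorem \ref{NEG}(ii) is a quantitative form of that idea. The mirror classes are built from the reflection maps of \cite{TZ13}, and resemble the recombining trajectories of ray-splitting billiards \cite{JSS}.

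Three problems remain. For a geodesic that is not a mirror, on a surface of variable negative curvature, we obtain density one but not the whole sequence. The same is true for non-mirror hypersurfaces in negative curvature when $m\ge3$. Finally, we do not know whether asymmetry alone gives goodness along a set of density one.

\section{Good hypersurfaces and Grauert tubes}

We take $\tau_0$ small and refer to \cite{Ze07,Ze12} for background. The metric extends holomorphically to $M_{\tau_0}$. The map $(\xi,\tau)\mapsto\gamma_\xi(i\tau)$ is a diffeomorphism from $S^*M\times(0,\tau_0)$ onto $M_{\tau_0}\setminus M$. The function $\rho(z)=-\frac14d^2(z,\bar z)$ is real analytic, where $d^2$ is the continuation of the squared distance.

Along a geodesic $\gamma$, the differential of $d^2$ in its first variable at $(\gamma(\zeta),\gamma(\zeta'))$ is $2(\zeta-\zeta')g(\dot\gamma(\zeta),\cdot)$. Continuing this identity to $\zeta=i\tau$, $\zeta'=-i\tau$ gives
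\begin{equation}\label{EIK}
2\partial\sqrt\rho=-i\,g(\dot\gamma_\xi(i\tau),\cdot)\qquad\text{at }\gamma_\xi(i\tau),\quad\tau>0 .
\end{equation}

We use two consequences of Boutet de Monvel's theorem on the Poisson kernel \cite{Ze07,Ze12,St}. The first is $\sup_{M_\tau}|\phi_j^\C|\le C_\tau\lambda_j^{m+1}e^{\tau\lambda_j}$. It implies
\begin{equation}\label{GROWTH}
u_j\le\sqrt\rho+o(1)\qquad\text{uniformly on }M_{\tau_0}.
\end{equation}
The second is that, for $0<\tau<\tau_0$, there is a positive $c_\tau\in C^\infty(S^*M)$ such that
\[
\lambda_j^{\frac{m-1}2}e^{-2\tau\lambda_j}\int_{S^*M}a(\xi)\,|\phi_j^\C(\gamma_\xi(i\tau))|^2\,d\mu_L
=\langle\mathrm{Op}(c_\tau a)\phi_j,\phi_j\rangle+o(1)
\]
for all $a\in C^\infty(S^*M)$. Since $\phi_j$ is real, the sign convention for $\xi$ is immaterial here. Hence, if $\scal$ has a single defect measure $\mu$ and $\xi\in\operatorname{supp}\mu$, then
\begin{equation}\label{CONTACT}
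\liminf_{j\in\scal}\ \sup_Vu_j\ge\tau\qquad\text{for every neighborhood $V$ of }\gamma_\xi(i\tau).
\end{equation}

\begin{lem}\label{PSH}
{\rm(a)} Let $v_j$ be plurisubharmonic and uniformly bounded above on a connected complex manifold. Either $v_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a plurisubharmonic function $v$. Along that subsequence, $\limsup v_j(z_j)\le v(z)$ whenever $z_j\to z$.

{\rm(b)} Let $O\subset H'$ be open, $y\in O$ and $0<s<1$. Then $y$ has a neighborhood $V$ in $H'_\C$ such that $\sup_Vv\le s\sup_Ov+(1-s)\sup_{H'_\C}v$ for every plurisubharmonic $v$ on $H'_\C$.
\end{lem}

Part (a) is \cite[Theorems 3.2.12--13]{Ho}. Part (b) is the two-constants theorem, applied in a chart on the complex line through $z$ and $\operatorname{Re}z$. Together they show that $H$ is $\scal$-bad exactly when $u_j\to-\infty$ locally uniformly on $H'_\C$. Note also that $H$ is $\scal$-good exactly when it is not bad for any subsequence of $\scal$.

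\begin{prop}[\cite{TZ21}]\label{GOOD}
If $H$ is $\scal$-good, there is a constant $A$ such that \eqref{UB} holds for all $j\in\scal$ with $\phi_j|_H\not\equiv0$.
\end{prop}

Indeed, Lemma \ref{PSH} gives $\sup_O|\phi_j|\ge e^{-C_O\lambda_j}$ on each ball $O\subset H'$. By \eqref{GROWTH}, the zero estimate of \cite[\S6]{DF} then applies in finitely many charts covering $\overline H$.

The next lemma will be used for mirrors.

\begin{lem}\label{CAUCHY}
Let $X$ be a connected Riemannian cover of $M$, and let $H_0\subset X$ be a hypersurface. Suppose that $(\Delta+\lambda_j^2)e_j=0$ on $X$, that $e_j$ extends to the lifted tube with $|e_j^\C|\le e^{C\lambda_j}$, and that $e_j$ has zero normal derivative on $H_0$. If $\lambda_j^{-1}\log\sup_{H_0}|e_j|\to-\infty$, then $\lambda_j^{-1}\log|e_j|\to-\infty$ locally uniformly on $X$.
\end{lem}

\begin{proof}
The functions $e^{\lambda_js}e_j(x)$ are harmonic on $\R_s\times X$, so they solve one fixed analytic equation. By Lemma \ref{PSH}(b), their Cauchy data are at most $e^{-A_j\lambda_j}$, with $A_j\to\infty$, on a fixed complex neighborhood of a point in the complexification of $\R\times H_0$. The linear Cauchy--Kovalevskaya theorem bounds the solutions by $Ce^{-A_j\lambda_j}$ on a fixed complex open set. Now apply Lemma \ref{PSH}(a) on the lifted tube.
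\end{proof}

\section{Proof of Theorem \ref{CONTROL}}

Call $z=\gamma_\xi(i\tau)\in H_\C$, with $\tau>0$, a \emph{transversal point} if $\dot\gamma_\xi(i\tau)$ is not tangent to $H_\C$.

\begin{lem}\label{MISS}
The set $\FL_\C(H)$ is open and flow invariant. If $H$ is not totally geodesic, it is non-empty, and the transversal points are dense in $H_\C$.
\end{lem}

\begin{proof}
Invariance is clear. Openness holds because simple zeros of holomorphic functions persist under perturbation.

Suppose that the second fundamental form does not vanish on a unit vector $v\in T_yH$. Let $x$ be the signed distance to $H$ near $y$. For one choice of sign, the geodesic tangent to $v$ has $x(t)=kt^2+O(t^3)$ with $k>0$. Parallel transport $v$ along the normal geodesic to $x=\epsilon>0$. The resulting geodesic has $x_\epsilon(0)=\epsilon$ and $\dot x_\epsilon(0)=0$, so
\[
\epsilon^{-1}x_\epsilon(\sqrt\epsilon\,\zeta)\longrightarrow1+k\zeta^2\qquad(\epsilon\to0)
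\]
locally uniformly on $\C$. By Hurwitz's theorem, $x_\epsilon$ has a simple zero at $\sqrt\epsilon\,(i/\sqrt k+o(1))$. This gives a transversal point.

If $f$ is a local defining function of $H_\C$, then by \eqref{EIK} a non-real point is transversal exactly when $g^{-1}(\partial\rho,df)\ne0$. This expression is real analytic and $H_\C$ is connected, so its zero set is nowhere dense.
\end{proof}

The next proposition is the main step. Its proof rescales at a maximum point, as in the Wiman--Valiron method.

\begin{prop}\label{KEY}
Suppose that $\scal$ has a single defect measure $\mu$, that $\xi\in\operatorname{supp}\mu$, and that $z_0=\gamma_\xi(i\tau)$ is a transversal point. Then there are $w_j\in H_\C$ with $w_j\to z_0$ and $u_j(w_j)\to\tau$ along $\scal$.
\end{prop}

\begin{proof}
Choose holomorphic coordinates $z=(z',z_m)$ on a small closed ball $B$ centered at $z_0=0$, in which $H_\C=\{z_m=0\}$. Put $\ell=2\partial\sqrt\rho(0)$. By \eqref{EIK} and transversality,
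\[
g^{-1}(\ell,\ell)=-1,\qquad\beta:=g^{-1}(\ell,dz_m)\ne0 .
\]
Fix $\kappa>0$ with $\kappa|g^{mm}(0)|<2|\beta|$, and set
\[
\Psi(z)=\sqrt\rho(z)+|z|^2+\kappa|z_m| .
\]
Let $p_j$ be a maximum point of $u_j-\Psi$ on $B$. By \eqref{CONTACT} the maximum is at least $-o(1)$, and by \eqref{GROWTH} it is at most $o(1)-|p_j|^2$. Hence $p_j\to0$ and $u_j(p_j)\to\tau$.

Define
\[
F_j(\zeta)=\frac{\phi_j^\C(p_j+\zeta/\lambda_j)}{\phi_j^\C(p_j)},\qquad a_j=\lambda_j\,p_{j,m}.
\]
By maximality, $\log|F_j(\zeta)|\le\lambda_j\big(\Psi(p_j+\zeta/\lambda_j)-\Psi(p_j)\big)$. Since $\sqrt\rho$ is smooth near $z_0$, this gives
\begin{equation}\label{BLOW}
\log|F_j(\zeta)|\le\operatorname{Re}(\ell\cdot\zeta)+\kappa\big(|a_j+\zeta_m|-|a_j|\big)+o(1)
\end{equation}
locally uniformly on $\C^m$. The bracket is at most $|\zeta_m|$, so the $F_j$ form a normal family. Any limit $F$ is entire and satisfies
\[
F(0)=1,\qquad\sum_{a,b}g^{ab}(0)\,\partial_a\partial_bF+F=0,\qquad|e^{-\ell\cdot\zeta}F(\zeta)|\le e^{\kappa|\zeta_m|}.
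\]

By Liouville's theorem in $\zeta'$, we have $F=e^{\ell\cdot\zeta}f(\zeta_m)$. The equation becomes
\[
g^{mm}(0)f''+2\beta f'=0 .
\]
A non-constant solution exists only if $g^{mm}(0)\neq0$, and it then has exponential type $2|\beta|/|g^{mm}(0)|>\kappa$. So $f\equiv1$, and $F_j\to e^{\ell\cdot\zeta}$ locally uniformly.

Now take $\zeta'=0$ and $\zeta_m=-a_j/\max(1,|a_j|)$ in \eqref{BLOW}. We get $\kappa\min(1,|a_j|)\le o(1)$, so $a_j\to0$. The point $w_j=(p_j',0)$ lies on $H_\C$, and
\[
\phi_j^\C(w_j)/\phi_j^\C(p_j)=F_j(0,-a_j)\to1 .
\]
Therefore $u_j(w_j)\to\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CONTROL}]
(i) Otherwise $H$ is bad for a subsequence, which we may take to have a single defect measure $\mu$. The support of $\mu$ is flow invariant and meets $\FL_\C(H)$, so Proposition \ref{KEY} applies at some transversal point. This contradicts $u_j\to-\infty$ on $H_\C$.

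(ii) By (i) and Lemma \ref{PSH}(a), every subsequence has a further subsequence with a single defect measure and with a plurisubharmonic limit $v$ in $L^1_{\rm loc}(H_\C)$. By \eqref{GROWTH}, $v\le\sqrt\rho$. By Proposition \ref{KEY} and Lemma \ref{PSH}(a), $v\ge\sqrt\rho$ at all transversal points. These are dense and $v$ is upper semicontinuous, so $v=\sqrt\rho$. This proves convergence along $\scal$.

Since $\sqrt\rho\ge0$, Lemma \ref{PSH}(b) now gives $s\liminf\sup_Hu_j+(1-s)\tau_0\ge0$ for every $s<1$. Let $s\to1$ and use \eqref{GROWTH}.
\end{proof}

\section{Proof of Theorem \ref{ANOSOV}}

By analyticity, no subarc of $\ccal$ is geodesic. The asserted bound is additive in $L$, so we may assume that $\ccal$ is an embedded arc. We use $\alpha$ to identify $H_\C$ with a neighborhood of $[0,L]$ in $\C$.

On a compact surface with Anosov geodesic flow, every defect measure has support $S^*M$ \cite{DJN}. Theorem \ref{CONTROL}(ii) therefore applies to the whole sequence. It gives the lower bound, and also $u_j\circ\alpha\to v:=\sqrt\rho\circ\alpha$ in $L^1_{\rm loc}$. Taking Laplacians,
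\[
\frac1{\lambda_j}\sum_{\phi_j^\C(\alpha(\zeta))=0}\delta_\zeta\longrightarrow\frac1{2\pi}\Delta v
\]
weakly as positive measures, with zeros counted by multiplicity.

Since $\alpha$ has unit speed, $d^2(\alpha(\zeta),\alpha(\zeta'))=(\zeta-\zeta')^2h(\zeta,\zeta')$ with $h=1$ on the diagonal. So near the real axis $v(s+i\tau)=|\tau|\,w(s,\tau)$, where $w$ is smooth and $w(s,0)=1$. Thus $\Delta v$ is $2\,ds\otimes\delta_0(\tau)$ plus a locally bounded function. The limit measure gives mass $L/\pi$ to the compact set $[0,L]$, and the upper bound follows. \qed

\section{Mirror classes and the geometry of flowouts}

A transversal crossing of $H$ persists under perturbation. So each passage from $\xi$ to a mirror image extends to a smooth map near $\xi$. Extended homogeneously, this is one of the reflection maps of \cite{TZ13}: a canonical transformation that preserves $|\xi|_g$ and $\mu_L$, and locally commutes with $G^t$.

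We call compositions of such maps \emph{branches}. Every element of $[\xi]$ is the value at $\xi$ of a branch, and countably many branches suffice for all $\xi$. The function $\nn$ is flow invariant, and the sets $\{\nn\ge n\}$ are open. Also $\nn\ge2$ on $\FL(H)$ and $\nn=1$ elsewhere.

A \emph{flow box} is a set $U=\{G^s\xi:\xi\in\Sigma_0,\ |s|<\epsilon\}$, where $\Sigma_0\Subset\Sigma$ is a small open set and $\epsilon$ is small. It carries the branch $R(G^s\xi)=G^sr\xi$, whose differential is bounded on $U$.

\begin{lem}\label{REC}
For almost every $\xi\in U$ with $\nn(\xi)<\infty$, there are infinitely many integers $k>0$ such that $G^k\xi\in U$ and the maps $RG^k$ and $G^kR$ have the same value and the same differential at $\xi$.
\end{lem}

\begin{proof}
Fix $n$ and let $Y=\{(\xi,\xi'):\nn(\xi)\le n,\ \xi'\in[\xi]\}$. Give $Y$ the measure
\[
E\mapsto\int\#\{\xi':(\xi,\xi')\in E\}\,d\mu_L(\xi).
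\]
It is finite and invariant under $G^1\times G^1$. Apply Poincar\'e recurrence to the graph of $R$ over $U\cap\{\nn\le n\}$. This gives the statement about values. Two smooth maps have the same differential at almost every point where they agree, and there are only countably many $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
In Lemma \ref{REC}, write $\xi=G^s\xi_1$ and $G^k\xi=G^{s'}\xi_2$ with $\xi_i\in\Sigma$. Then $T=k+s-s'$ satisfies $G^T\xi_1=\xi_2$ and $G^Tr\xi_1=r\xi_2$. So asymmetry forces $\nn=\infty$ almost everywhere on each flow box, and hence on $\FL(H)$. This proves (i).

Part (ii) follows from $\nn\ge2$ on $\FL(H)$. In (iii), $\FL_\C(H)$ has full measure by Lemma \ref{MISS} and ergodicity.
\end{proof}

\section{Proof of Theorem \ref{DENSITY}}

Let
\[
\bcal=\{j:\ \sup\nolimits_{H_\C}|\phi_j^\C|\le\lambda_j^{-1}\}.
\]
By Lemma \ref{PSH}, $H$ is good along the complement of $\bcal$. We must show that $\bcal$ has upper density at most $\theta(H)$. All operators in this section have order zero, and we identify subsets of $S^*M$ with cones.

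\subsection{Relating an eigenfunction to its mirror images}

\begin{lem}\label{FIO}
Let $R$ be a branch defined near $\xi_0$. There are a neighborhood $V$ of $\xi_0$ and a Fourier integral operator $F$ associated with $R^{-1}$ such that $FF^*$ has principal symbol $1$ on $V$, and
\[
\|P(F-I)\phi_j\|_{L^2}\to0\qquad(j\in\bcal)
\]
for every pseudodifferential operator $P$ microsupported in $V$.
\end{lem}

\begin{proof}
The property passes to compositions, by Egorov's theorem and the identity $F_1F_2-I=F_1(F_2-I)+(F_1-I)$. It is also preserved under conjugation by $e^{-it\sqrt{-\Delta}}$, of which $\phi_j$ is an eigenvector. So we may assume that $\xi_0\in\Sigma$ and that $R$ is the branch of a flow box.

Let $y_0$ be the base point of $\xi_0$, and put
\[
Wf(t,y)=\psi(t,y)\,(e^{-it\sqrt{-\Delta}}f)(y),\qquad(t,y)\in\R\times H,
\]
where $\psi\in C_c^\infty(\R\times H)$ equals $1$ near $(0,y_0)$. Then $\|W\phi_j\|_{L^2}\to0$ along $\bcal$.

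The structure of $W$ is standard \cite{Ta,TZ13}. For $\xi\in T_y^*M$ with $y\in H$, its canonical relation sends $G^{-t}\xi$ to $(t,y,\omega,\eta)=(t,y,-|\xi|,\xi|_{T_yH})$. Near the image $q_0$ of $\xi_0$ we have $|\eta|<|\omega|$, and the relation consists of two canonical graphs $\kappa_\pm$. They are defined near $\xi_0$ and $r\xi_0$ respectively, and $\kappa_+=\kappa_-\circ R$.

Let $Q$ be a microlocal cutoff to a small neighborhood of $q_0$, equal to the identity near $q_0$. Then $QW=W_++W_-$ modulo smoothing operators, with $W_\pm$ associated with $\kappa_\pm$. Near $q_0$, both operators $W_\pm W_\pm^*$ have principal symbol $(1-|\eta|^2/\omega^2)^{-1/2}$.

Set $F=-W_+^{-1}W_-$, where $W_+^{-1}$ is a microlocal parametrix. Then $FF^*$ has symbol $1$ near $\xi_0$, and $P(F-I)=-PW_+^{-1}QW$ modulo smoothing operators.
\end{proof}

\subsection{The trace estimate}
Choose $\lambda\to\infty$ along a sequence that realizes the upper density of $\bcal$ and for which the limits
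\[
\int a\,d\nu=\lim\frac1{N(\lambda)}\sum_{j\in\bcal,\ \lambda_j\le\lambda}\langle\mathrm{Op}(a)\phi_j,\phi_j\rangle
\]
exist. Then $\nu$ is a positive measure on $S^*M$ whose mass is the upper density of $\bcal$.

For large $j\in\bcal$ we have $u_j\le0$ on $H_\C$. By Proposition \ref{KEY}, no defect measure of $\bcal$ charges the open set $\FL_\C(H)$. Hence $\nu(\FL_\C(H))=0$. It remains to prove, for each $n$, that $\nu\le\mu_L/n$ on the open set $\{\nn\ge n\}$.

Let $\nn(\xi_0)\ge n$. Choose branches $R_1,\dots,R_n$ and a small neighborhood $V$ of $\xi_0$ such that the sets $R_iV$ are disjoint. Let $F_i$ be given by Lemma \ref{FIO}. For $P$ microsupported in $V$, with principal symbol $a$, put
\[
T=\frac1n\sum_{i=1}^nPF_i .
\]
Then $\|T\phi_j-P\phi_j\|\to0$ along $\bcal$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-1-\epsilon,1+\epsilon]$. Put $\chi_\lambda=\chi(\sqrt{-\Delta}/\lambda)$. Adding the non-negative terms with $j\notin\bcal$, we get
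\[
\int|a|^2d\nu\le\limsup\frac{\operatorname{Tr}(T\chi_\lambda T^*)}{N(\lambda)}
=\limsup\frac1{n^2N(\lambda)}\sum_{i,l}\operatorname{Tr}(PF_i\chi_\lambda F_l^*P^*).
\]

The $\chi_\lambda$ form a bounded family of pseudodifferential operators. Since $R_iV\cap R_lV=\emptyset$, the terms with $i\ne l$ are uniformly smoothing and have trace $O(1)$. For $i=l$, the non-negative operator $F_i^*P^*PF_i$ has symbol $|a|^2\circ R_i^{-1}$, and $R_i$ preserves $\mu_L$. By the local Weyl law, each such trace is at most
\[
\Big((1+\epsilon)^m\int|a|^2d\mu_L+o(1)\Big)N(\lambda).
\]
Letting $\epsilon\to0$ gives $\int|a|^2d\nu\le\frac1n\int|a|^2d\mu_L$. Hence $\nu(S^*M)\le\theta(H)$, and Proposition \ref{GOOD} gives \eqref{UB}. \qed

\section{Proof of Theorem \ref{SEP}}

Let $\Omega$ be the domain of smaller volume. By the spectral inequality \cite{JL}, there is $C_0$ such that, for $\lambda\ge1$,
\begin{equation}\label{JL}
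\|u\|_{L^2(M)}\le e^{C_0\lambda}\|u\|_{L^2(\Omega)},\qquad u\in\operatorname{span}\{\phi_j:\lambda_j\le\lambda\}.
\end{equation}
In this section, let $\bcal=\{j:\sup_H|\phi_j|\le e^{-2(C_0+1)\lambda_j}\}$ and $J=\{j\in\bcal:\lambda/2<\lambda_j\le\lambda\}$.

For $j\in J$, let $h_j$ be the harmonic function on $\Omega$ with boundary values $\phi_j|_H$. By the maximum principle, $|h_j|\le e^{-(C_0+1)\lambda}$. The function $\phi_j-h_j$ vanishes on $H$, and $(\Delta+\lambda_j^2)(\phi_j-h_j)=-\lambda_j^2h_j$. Let $\Pi$ be the spectral projector of the Dirichlet realization of $-\Delta$ on $\Omega$ for the interval $[\lambda^2/4-1,\lambda^2+1]$. The spectral theorem gives
\[
\|(I-\Pi)(\phi_j|_\Omega)\|_{L^2(\Omega)}\le C\lambda^2e^{-(C_0+1)\lambda}.
\]

If $\#J>\operatorname{rank}\Pi$, some unit vector $u$ in the span of these $\phi_j$ has $\Pi(u|_\Omega)=0$. Then $\|u\|_{L^2(\Omega)}\le C\lambda^{2+m/2}e^{-(C_0+1)\lambda}$, which contradicts \eqref{JL} for large $\lambda$. So, by Weyl's law on $\Omega$ and on $M$,
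\[
\#J\le\Big(\frac{\vol\Omega}{\vol M}+o(1)\Big)\big(N(\lambda)-N(\lambda/2)\big).
\]
Sum over dyadic intervals, and take $\scal$ to be the complement of $\bcal$. \qed

\section{Proof of Theorems \ref{NEG} and \ref{HYP}}

\subsection{Finite classes force a mirror}
We prove Theorem \ref{NEG}(i). The flow is ergodic, so $\nn$ is constant almost everywhere. If the constant is $\infty$, then $\theta(H)=0$ and Theorem \ref{DENSITY} applies. Assume that it is finite. We show that $H$ is a mirror.

Let $E^s$ be the stable bundle, let $\xi$ be as in Lemma \ref{REC}, and let $v\in E^s(\xi)$. Along the integers $k$ of that lemma,
\[
dG^k\,dR\,v=dR\,dG^kv\to0,
\]
so $dR\,v\in E^s(R\xi)$. By continuity, $dR$ preserves $E^s$ everywhere on each flow box. A curve tangent to $E^s$ is contracted by the flow, so it lies in a stable leaf. Since $R$ also commutes with the flow, it maps local weak stable leaves into local weak stable leaves.

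In negative curvature, the weak stable leaf through $\xi$ is locally the graph of $db$, where $|db|=1$ and $-b$ is a Busemann function. The leaves are uniformly transverse to the fibers, and they vary continuously in every $C^k$ topology \cite{HPS}. So each derivative of $b$ at the base point of $\xi$ is bounded uniformly in $\xi\in S^*M$.

Take Fermi coordinates $(y,x)$ near a point of $H=\{x=0\}$, so that $|\xi|^2=\xi_x^2+q(x,y,\eta)$. Put $\sigma(y,x)=(y,-x)$. If $\sigma$ is not a local isometry, then by analyticity
\[
q(x,y,\eta)-q(-x,y,\eta)=x^kq_k(y,\eta)+O(x^{k+1})
\]
for some $k\ge1$ and $q_k\not\equiv0$.

Fix $y_0$ and $\xi=(\eta,\xi_x)\in\Sigma$ over $y_0$. Let $b$ and $b'$ define the leaves through $\xi$ and $r\xi$, with equal values at $y_0$. Since $R=r$ on $\Sigma$, we have $db'=r(db)$ on $H$ near $y_0$. Thus $b$ and $\tilde b=b'\circ\sigma$ have the same Cauchy data there. Subtracting their eikonal equations, we find that $w=b-\tilde b$ satisfies
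\[
(\partial_xb+\partial_x\tilde b)\,\partial_xw+O(|d_yw|)=-x^kq_k(y,d_y\tilde b)+O(x^{k+1}).
\]
Expand $w\sim\sum_{l\ge1}x^lw_l(y)$. Since $\partial_xb\ne0$ near $y_0$, comparing powers of $x$ gives $w_1=\dots=w_k=0$ near $y_0$, and then
\[
2(k+1)\,\xi_x\,w_{k+1}(y_0)=-q_k(y_0,\eta).
\]
Here $w_{k+1}(y_0)$ is bounded independently of $\xi$. Letting $\xi_x\to0$ gives $q_k(y_0,\eta)=0$ for all unit $\eta$ and all $y_0$, a contradiction.

So $\sigma$ is a local isometry. Since $\tilde M$ is complete, simply connected and analytic, a lift of $\sigma$ extends to a global isometry \cite[Chapter VI, \S6]{KN}. Hence $H$ is a mirror.

\subsection{Mirrors of non-discrete groups}
We prove Theorem \ref{NEG}(ii). By a theorem of Eberlein \cite{Eb}, the universal cover of a compact negatively curved manifold is a symmetric space unless its isometry group is discrete. So the identity component $\mathbf G$ of $\operatorname{Isom}(\tilde M)$ is a non-compact simple Lie group of finite index, acting transitively.

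The Lie algebra of $\overline\Lambda$ is non-zero and invariant under the lattice $\Gamma\cap\mathbf G$. By Borel's density theorem it is an ideal of the Lie algebra $\mathfrak g$ of $\mathbf G$. Hence $\Lambda\cap\mathbf G$ is dense in $\mathbf G$.

Suppose that $H$ is bad along some sequence, and put $f_j=\phi_j^2$ on $\tilde M$. Apply Lemma \ref{CAUCHY} to $\phi_j+\phi_j\circ\sigma$. It gives
\begin{equation}\label{ALMOST}
f_j\circ h-f_j=O(e^{-\lambda_j})\quad\text{on compact sets}
\end{equation}
for $h=\sigma$, and therefore for each fixed $h\in\Lambda$. We carry this almost-invariance down to scales below the wavelength, using the commutator construction of Solovay and Kitaev \cite{KSV}.

Fix a norm and a basis $X_1,\dots,X_d$ of $\mathfrak g$. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, some $d$ of the brackets $[X_i,X_l]$ also form a basis. Choose $\delta>0$ so that both families remain bases when each $X_i$ is moved by at most $\delta$. An \emph{$\epsilon$-frame} is a family $h_i=\exp Y_i$ with $|Y_i-\epsilon X_i|\le\delta\epsilon$.

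Given an $\epsilon$-frame with $\epsilon$ small, the $d$ chosen group commutators have the form $\exp Z_a$, with $Z_a=[Y_i,Y_l]+O(\epsilon^3)$. The vectors $\epsilon^{-2}Z_a$ thus range over a compact set of bases. For each $i$, rounding gives integers $n_a=O(\epsilon^{-1/2})$ with $\sum_an_aZ_a=\epsilon^{3/2}X_i+O(\epsilon^2)$. Then
\[
\prod_a(\exp Z_a)^{n_a}=\exp\big(\epsilon^{3/2}X_i+O(\epsilon^2)\big).
\]
So for $\epsilon\le\epsilon_0$ we obtain an $\epsilon^{3/2}$-frame. Its elements are words of length at most $\epsilon^{-1}$ in the $h_i^{\pm1}$, and all their subwords are within $O(\epsilon)$ of the identity.

Start with an $\epsilon_0$-frame in $\Lambda$, which exists by density. Iterating gives $\epsilon_k$-frames $h_{k,i}$ with $\epsilon_{k+1}=\epsilon_k^{3/2}$. Fix $o\in\tilde M$ and put
\[
E_k=\max_i\sup_{B(o,R_k)}|f_j\circ h_{k,i}-f_j|,\qquad R_{k+1}=R_k-C\epsilon_k .
\]
Here $C$ is so large that the subwords at step $k$ move $o$ by at most $C\epsilon_k$, and $R_0$ is so large that all $R_k$ exceed the diameter of $M$. Telescoping along a word gives
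\[
E_{k+1}\le\epsilon_k^{-1}E_k=(\epsilon_k/\epsilon_{k+1})^2E_k .
\]
Hence $E_k\le\epsilon_k^{-2}E_0\le C\epsilon_k^{-2}e^{-\lambda_j}$, by \eqref{ALMOST}.

Take $p$ such that $\|f_j\|_{C^2}\le\lambda_j^{p-1}$ for large $j$, and choose $k$ with $\lambda_j^{-3p/2}<\epsilon_k\le\lambda_j^{-p}$. The Killing fields $\epsilon_k^{-1}\log h_{k,i}$ span the tangent spaces uniformly over $B(o,R_0)$. Taylor's formula along their flows gives
\[
\sup_M|\nabla f_j|\le C\big(\epsilon_k^{-1}E_k+\epsilon_k\lambda_j^{p-1}\big)\longrightarrow0 .
\]
This is impossible, because $f_j$ has a zero and $\int_Mf_j=1$. So $H$ is completely good.

\subsection{Mirrors of discrete groups}
We prove Theorem \ref{NEG}(iii). Since $\Gamma$ is cocompact, it has finite index in $\Lambda$. So $M_0=(\Gamma\cap\sigma\Gamma\sigma)\backslash\tilde M$ is a compact cover of $M$ on which $\sigma$ acts. Its fixed set contains a hypersurface $H_0$ that covers $H$.

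If $\phi_j|_H\not\equiv0$, let $e_j$ be the $L^2(M_0)$-normalization of $\phi_j+\phi_j\circ\sigma$. This eigenfunction has zero normal derivative on $H_0$, and its restriction to $H_0$ is a non-zero multiple of that of $\phi_j$. Since $\|e_j\|=1$, Lemma \ref{CAUCHY} shows that $H_0$ is not bad for any subsequence of the $e_j$. Proposition \ref{GOOD}, applied on $M_0$, gives \eqref{UB}. This completes the proof of Theorem \ref{NEG}. \qed

\subsection{Hyperbolic surfaces}
We prove Theorem \ref{HYP}. If $\ccal$ is not a geodesic, use Theorem \ref{ANOSOV}. If it is a geodesic, cut it into embedded arcs. Each is a mirror, since $\mathbb H^2$ has a reflection in every geodesic. Theorem \ref{NEG}(ii) and (iii) and Proposition \ref{GOOD} then give the bound. Complete goodness can fail only in case (iii). In that case the geodesic is closed, because it is covered by a component of the fixed set of $\sigma$ in the compact surface $M_0$. \qed

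\section{Examples}\label{EX}

\subsection{The round sphere}
Let $H$ be the equator of $S^2$. Then $\FL(H)$ has full measure and the two sides have equal area. So Theorems \ref{DENSITY} and \ref{SEP} each give a good set of lower density at least $\frac12$. In the standard basis, $l$ of the $2l+1$ harmonics of degree $l$ vanish on $H$. Both bounds are therefore attained.

Now let $H=\{x_3=c\}$ with $0<c<1$. A great circle with $x_3(t)=h\cos t$, where $h$ is slightly less than $c$, misses $H$. It meets $H_\C$ transversally at the time $i\tau$ with $\cosh\tau=c/h$. So $\FL_\C(H)\setminus\FL(H)$ has positive measure.

\subsection{The flat torus}
Asymmetry and full flowout do not imply complete goodness, a possibility raised in \cite{TZ21}. On $\R^2/\Z^2$, let $H=\{(s,as):|s|<\frac14\}$. Here $a\in(0,1)$ is irrational and satisfies $|q_ka-p_k|\le e^{-kq_k}$ for integers $p_k$ and $q_k\to\infty$.

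Every line of irrational slope other than $a$ crosses $H$, so $\mu_L(\FL(H))=1$. If $G^Tr\xi=rG^T\xi$ with $T\ne0$, then $T(\xi-r\xi)$ is a non-zero integer vector normal to $H$. No such vector exists, so $H$ is asymmetric. Yet $H$ is bad for the eigenfunctions $\sqrt2\sin2\pi(p_kx_1-q_kx_2)$.

\end{document}
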